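# Global large-data solutions of the three-dimensional Oldroyd-B system with stress diffusion

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct global solutions of the three-dimensional Oldroyd-B and Johnson–Segalman systems with stress diffusion, for all data of finite free energy and without modifying the model. The momentum equation holds in the sense of distributions and the stress equation in the renormalized sense. Neither contains a defect measure. The solutions are strong outside a compact set of times of zero $\frac12$-dimensional Hausdorff measure. They are smooth in space outside a closed set of parabolic dimension at most one, and they satisfy weak–strong uniqueness.

## 1. The problem and the results

Let $\Omega\subset\mathbb R^3$ be a smooth bounded domain. Everything below also holds on $\mathbb T^3$, with velocities of mean zero. We study
$$
\begin{aligned}
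&\partial_tv+v\cdot\nabla v-\nu\Delta v+\nabla\pi=a\operatorname{div}B,\qquad \operatorname{div}v=0,\\
&\partial_tB+v\cdot\nabla B-\varepsilon\Delta B=R(B,\nabla v),\\
&v=0,\quad \partial_nB=0\quad\text{on }\partial\Omega ,
\end{aligned}\tag{1.1}
$$
where $(\nabla v)_{ij}=\partial_jv_i$ and
$$
R(B,X)=LB+BL^{T}-\kappa(B-I),\qquad L=\tfrac{a+1}2X+\tfrac{a-1}2X^T .
$$
The conformation tensor $B$ takes values in the space $\mathrm{Sym}$ of symmetric $3\times3$ matrices. The constants $\nu,\varepsilon,\kappa>0$ and $a\in[-1,1]$ are arbitrary, and the elastic modulus is scaled to one. The case $a=1$ is the Oldroyd-B model. We write
$$
b=\operatorname{tr}B,\qquad \psi(B)=b-3-\log\det B .
$$
Note that $|B|\le b$ for $B\ge0$, and that
$$
\operatorname{tr}R(B,X)=2aB:X-\kappa(b-3).\tag{1.2}
$$

### Previous results

Bulíček, Málek, Průša and Süli [7] asked how far Leray's large-data theory [15] extends to viscoelastic fluids with stress diffusion. They treated a model in which the conformation tensor is a multiple of the identity. For tensorial models the following is known.

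- In two dimensions, the diffusive Oldroyd-B system has global weak solutions (Barrett–Boyaval [2]) and global regular solutions (Constantin–Kliegl [9]).
- In three dimensions, weak solutions are available for models whose structure gives an $L^2$ bound on the stress or the conformation tensor. Examples are the corotational case $a=0$ (Lions–Masmoudi [16]) and Giesekus-type models (Masmoudi [17], Bulíček–Los–Málek [6]). These results need no diffusion.
- Bathory, Bulíček and Málek [4] treat the diffusive three-dimensional problem after adding a positive multiple of $|B-I|^2$ to the free energy. This adds a quadratic term to the stress and excludes (1.1).
- For the Hookean dumbbell model, whose macroscopic closure is (1.1) with $a=1$, Barrett–Süli [3] and Dębiec–Süli [10] obtain three-dimensional solutions with a defect measure in the momentum equation. See [1] for energy-variational solutions of related models.

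For (1.1) itself, global large-data existence in three dimensions is recorded as open in [3, 4, 10]. The energy bounds $B$ only in $L^\infty_tL^1_x$. This neither excludes concentration of the stress nor gives a meaning to the product $\nabla v\,B$.

### Definition and theorems

Let $H$ and $V$ be the usual solenoidal subspaces of $L^2$ and $H^1_0$. We write $L^pL^q$ for $L^p_tL^q_x$. The space $W^{2,1}_q$ consists of functions with two space derivatives and one time derivative in $L^q$.

Call $\Phi\in C^2(\mathrm{Sym})$ *admissible* if
$$
|D^j\Phi(B)|\le C(1+b)^{2/3-j}\qquad\text{for }B\ge0,\quad j=0,1,2 .
$$
For $\varphi\in C_c^\infty([0,\infty)\times\overline\Omega)$ put
$$
\begin{aligned}
\mathcal N(\Phi,\varphi)={}&\iint\Big\{-\Phi(B)(\partial_t\varphi+v\cdot\nabla\varphi)+\varepsilon\nabla\Phi(B)\cdot\nabla\varphi\Big\}-\int_\Omega\Phi(B_0)\varphi(0)\\
&+\iint\Big\{\varepsilon\sum_jD^2\Phi(B)[\partial_jB,\partial_jB]-D\Phi(B):R(B,\nabla v)\Big\}\varphi .
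\end{aligned}
$$
The identity $\mathcal N=0$ is the stress equation tested with $D\Phi(B)\varphi$. It includes the initial and boundary conditions.

**Definition.** A pair $(v,B)$ is a *renormalized solution* with data $(v_0,B_0)$ if the following hold.

**(a)** $B\ge0$, and on every bounded time interval
$$
v\in C_wH\cap L^2V,\qquad B\in L^\infty L^1\cap L^{4/3}L^{4/3}\cap L^1W^{1,1},\qquad (1+b)^{-2/3}\nabla B\in L^2L^2 .
$$

**(b)** For every solenoidal $\phi\in C_c^\infty([0,\infty)\times\overline\Omega)$ vanishing on $\partial\Omega$,
$$
\iint v\cdot\partial_t\phi+(v\otimes v-\nu\nabla v-aB):\nabla\phi=-\int_\Omega v_0\cdot\phi(0).
$$

**(c)** $\mathcal N(\Phi,\varphi)=0$ for all admissible $\Phi$ and all $\varphi$.

**(d)** For $s=0$ and almost every $t>0$,
$$
\Big[\int_\Omega|v|^2+b\Big]_s^t+\int_s^t\!\!\int_\Omega2\nu|\nabla v|^2+\kappa(b-3)\le0.\tag{1.3}
$$

By (a), all the integrals converge absolutely. The entries of $B(1+b)^{-1/3}$ are admissible, and this tensor determines $B$. So (c) contains the stress equation, in the ordinary distributional sense, after an invertible change of unknown.

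**Theorem 1 (existence and partial regularity).** *Let $v_0\in H$, and let $B_0$ be positive definite a.e. with $\psi(B_0)\in L^1(\Omega)$. Then (1.1) has a global renormalized solution with the following further properties.*

*(i) $B>0$ a.e., and for a.e. $t$*
$$
\Big[\int_\Omega|v|^2+\psi(B)\Big]_0^t+\int_0^t\!\!\int_\Omega2\nu|\nabla v|^2+\varepsilon|B^{-\frac12}\nabla B\,B^{-\frac12}|^2+\kappa\operatorname{tr}(B+B^{-1}-2I)\le0.\tag{1.4}
$$

*(ii) There is a compact set $\Sigma\subset[0,\infty)$ with $\mathcal H^{1/2}(\Sigma)=0$ such that, on each compact time interval disjoint from $\Sigma$,*
$$
v\in L^\infty V\cap L^2H^2,\qquad B\in L^\infty L^2\cap L^2H^1.\tag{1.5}
$$
*On these intervals the stress equation and its boundary condition hold in the ordinary weak sense. In particular, this is so for all large times.*

*(iii) There is a relatively closed set $S\subset(0,\infty)\times\Omega$ of parabolic Hausdorff dimension at most $1$, outside which $v$, $B$ and all their space derivatives are continuous and the stress equation holds classically.*

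Fix a basis $M_1,\dots,M_6$ of $\mathrm{Sym}$ consisting of positive definite matrices with $\sum M_i=I$. Suitable small perturbations of $I/6$ will do. Put
$$
\beta_i=1+M_i:B,\qquad \sigma(B)=(\beta_1^{1/2},\dots,\beta_6^{1/2}).
$$
For $B\ge 0$, each $\beta_i$ is comparable to $1+b$, and $|\sigma(B)|^2=6+b$. Moreover $B$ is an affine function of $(\beta_1,\dots,\beta_6)$.

**Theorem 2 (uniqueness and consistency).** *Let $(v,B)$ be any renormalized solution.*

*(i) Let $(\bar v,\bar B)\in W^{2,1}_6((0,T)\times\Omega)$ solve (1.1), with $\bar B\ge0$. Then*
$$
\mathcal E=\|v-\bar v\|_2^2+\|\sigma(B)-\sigma(\bar B)\|_2^2
$$
*satisfies $\mathcal E(t)\le e^{Ct}\mathcal E(0)$ for a.e. $t<T$, with $C$ independent of $(v,B)$. In particular, the two solutions coincide if their data do.*

*(ii) Suppose that $R(B,\nabla v)\in L^1((0,T)\times\Omega)$ and that*
$$
\big[\|v\|_2^2\big]_0^t=-2\int_0^t\!\!\int_\Omega\nu|\nabla v|^2+aB:\nabla v\qquad\text{for a.e. }t<T.
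$$
*Then the stress equation holds on $[0,T)$ in the ordinary weak sense.*

We do not prove that $\nabla v\,B$ is integrable across the singular set. There the stress equation is asserted only in the form (c).

The bound $B\in L^2L^2$, on which the usual weak formulation relies, is false for general finite-energy data. For example, take $v=0$ and $B=\vartheta I$, where $\partial_t\vartheta-\varepsilon\Delta\vartheta=\kappa(1-\vartheta)$ and $\vartheta(0)=1+|x-x_0|^{-11/4}$ with $x_0\in\Omega$.

### Method

The proof has three main steps.

1. The energy controls $\beta_i^{1/3}$ in $L^2H^1$. This excludes concentration of the stress, but it yields (c) only as an inequality for certain concave $\Phi$.
2. Two regularity arguments, one global in space and one local, confine any defect to $S\cup(\Sigma\times\partial\Omega)$.
3. This set has zero three-dimensional parabolic measure, and is therefore removable.

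The notion of renormalization follows DiPerna–Lions [11] and Fischer [12]. Testing with sublinear powers goes back to the $L^1$ theory of Boccardo–Gallouët [5]. Section 4 follows the outline of Leray's structure theorem. Section 5 uses ideas of Caffarelli–Kohn–Nirenberg [8] and Wolf's local pressure [21]. Hynd [14] proved partial regularity for a different model, with diffusion of the deformation gradient. In our setting the dissipation controls $\nabla B$ only on a logarithmic scale, and Lemmas 3, 5 and 6 are designed to overcome this.

## 2. The basic estimate

**Lemma 3.** *Let $O$ be $\Omega$ or the unit ball, and let $J$ be a time interval of length one. Let $v$ be bounded and solenoidal, let $g\ge0$, and let $\beta\in W^{2,1}_6(J\times O)$ satisfy $\inf\beta>0$ and*
$$
\partial_t\beta+v\cdot\nabla\beta-\varepsilon\Delta\beta\ge-g\beta .
$$
*Assume either that $\phi\in C_c^\infty(O)$ with $0\le\phi\le1$, or that $\phi=1$ and $v=0$, $\partial_n\beta=0$ on $\partial O$. Put $m=\sup_J\|\beta\|_{L^1(O)}$ and $\tilde g=g+|v||\nabla\phi|$. Then*
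$$
\|\phi\beta^{1/3}\|_{L^2(J;H^1(O))}\le C(O,\varepsilon,\phi)\,m^{1/3}\big(1+\|\tilde g\|_{L^2(J\times O)}\big).
$$

*Proof.* With $w=\beta^{1/3}$, the chain rule gives
$$
(\partial_t+v\cdot\nabla-\varepsilon\Delta)w^2\ge2\varepsilon|\nabla w|^2-\tfrac23gw^2 .
$$
Multiply by $\phi^2$ and integrate by parts. Young's and Hölder's inequalities give
$$
c\|\phi w\|_{H^1}^2\le\frac d{dt}\|\phi w\|_2^2+C\|w\|_2^2+C\|\tilde g\|_2\|w\|_3\|\phi w\|_6 .
$$
Since $\|w\|_3\le m^{1/3}$ and $H^1\subset L^6$, the last term is at most $\frac c2\|\phi w\|_{H^1}^2+Cm^{2/3}\|\tilde g\|_2^2$. Integrate over $J$ and use $\|w\|_2^2\le Cm^{2/3}$. ∎

We will combine this with
$$
\|\beta\|_{4/3}^{4/3}\le\|w\|_3^2\|w\|_6^2,\qquad \|\beta\|_{6/5}\le\|w\|_3^2\|w\|_6,\qquad\|\beta\|_2^{2/3}=\|w\|_6^2.\tag{2.1}
$$

## 3. Approximation and compactness

Unless stated otherwise, constants may depend on $\Omega$, the parameters and the initial free energy, but not on the approximation index $n$. Let $\mathcal A$ be the Stokes operator.

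### The approximate system

Put $\chi=(1+|B|^2/n)^{-1/2}$ and $\zeta=(1+|v|^2/n)^{-1}$. With the boundary conditions of (1.1), consider
$$
\begin{aligned}
&\partial_tv-\nu\Delta v+\nabla\pi=\operatorname{div}F,\qquad\operatorname{div}v=0,\qquad F=a\chi B-\zeta\,v\otimes v,\\
&\partial_tB+v\cdot\nabla B-\varepsilon\Delta B=R(B,\chi\nabla v).
\end{aligned}\tag{3.1}
$$
As data take solenoidal fields $v_{0,n}\in C_c^\infty$ converging to $v_0$ in $L^2$, and $B_{0,n}=e^{\Delta/n}B_0$, using the Neumann heat semigroup. Then $B_{0,n}$ is smooth and positive definite on $\overline\Omega$, and $B_{0,n}\to B_0$ in $L^1$. By Jensen's inequality, $\int\psi(B_{0,n})\le\int\psi(B_0)$.

For fixed $n$, $F$ is a bounded Lipschitz function of $(v,B)$, and $|R(B,\chi\nabla v)|\le C_n(1+|B|+|\nabla v|)$. Use Galerkin approximation with the Stokes and Neumann eigenfunctions. Testing successively with $v$, $B$, $\mathcal Av$ and $-\Delta B$ gives a global solution in $W^{2,1}_2$. The last test uses $v\in L^2L^\infty$.

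Thus $\nabla v,\nabla B\in L^{10/3}$ in space-time. Maximal $L^q$ regularity for the Stokes system [20] gives $v\in W^{2,1}_{10/3}\subset L^\infty$. Iterating maximal regularity in both equations yields a solution $(v_n,B_n)\in W^{2,1}_q((0,T)\times\Omega)$ for all finite $q$ and $T$. We often omit the index $n$.

Since $\operatorname{tr}L=0$, as long as $B>0$ we have
$$
(\partial_t+v\cdot\nabla-\varepsilon\Delta)\log\det B=\varepsilon|B^{-\frac12}\nabla B\,B^{-\frac12}|^2+\kappa(\operatorname{tr}B^{-1}-3).\tag{3.2}
$$
The minimum principle gives $\det B\ge e^{-3\kappa t}\min\det B_{0,n}$. By continuity, $B$ stays positive definite.

Next,
$$
2\zeta\,v\otimes v:\nabla v=\operatorname{div}(\xi v),\qquad 0\le \xi:=n\log(1+|v|^2/n)\le|v|^2.\tag{3.3}
$$
Test the momentum equation with $2v$ and use (1.2), (3.2) and (3.3). This shows that (1.3) and (1.4) hold for (3.1) with equality. Because $b\le2\psi(B)+C$,
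$$
\sup_{t\ge0}\big(\|v_n\|_2^2+\|b_n\|_1\big)+\int_0^\infty\|\nabla v_n\|_2^2\le C.\tag{3.4}
$$

Each $\beta_i$ satisfies the hypothesis of Lemma 3 with $g=C(1+|\nabla v|)$. By (2.1), uniformly over unit intervals $J$,
$$
\int_J\Big(\sum_i\|\beta_{i,n}^{1/3}\|_{H^1}^2+\|B_n\|_{4/3}^{4/3}+\|B_n\|_{6/5}^2+\|B_n\|_2^{2/3}\Big)\le C.\tag{3.5}
$$
In particular $(1+b_n)^{-2/3}\nabla B_n$ is bounded in $L^2(J\times\Omega)$.

### Passage to the limit

All convergences below are along a subsequence and on bounded time intervals. Since $F_n$ is bounded in $L^\infty L^1$, the Aubin–Lions lemma gives $v_n\to v$ strongly in $L^2L^2$. The convergence is also weak in $L^2V$, and $v\in C_wH$.

The function $w=\beta_{i,n}^{1/3}\ge1$ satisfies
$$
\partial_tw+\operatorname{div}(vw)-\varepsilon\Delta w=2\varepsilon|\nabla w|^2/w+O\big((1+|\nabla v|)w\big).
$$
Hence $\partial_tw$ is bounded in $L^1(H^3)^*$, and $w$ is compact in $L^2L^2$ by [19, Corollary 4]. Therefore $B_n\to B$ a.e., and by (3.5) also in $L^qL^q$ for $q<4/3$.

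The limit inherits (3.4) and (3.5). Since $\nabla\beta_i=3\beta_i^{2/3}\nabla\beta_i^{1/3}$, it satisfies (a). It satisfies (b) because $F_n\to aB-v\otimes v$ in $L^1$. It satisfies (1.3) for all $s<t$ outside a null set, and also for $s=0$.

Fatou's lemma gives $\psi(B)\in L^\infty L^1$, so $B>0$ a.e. By Egorov's theorem, space-time is exhausted, up to a null set, by sets on which $B_n\to B$ uniformly and $B,B^{-1}$ are bounded. On such sets $B_n^{-1/2}\nabla B_nB_n^{-1/2}$ converges weakly in $L^2$ to $B^{-1/2}\nabla B\,B^{-1/2}$. Lower semicontinuity now proves (1.4), and with it Theorem 1(i).

We also obtain a one-sided form of (c):
$$
\mathcal N(\Phi,\varphi)\ge0\quad\text{if }\varphi\ge0,\ \ \Phi=(k+M:B)^\gamma,\ \ k>0,\ M>0,\ 0<\gamma\le\tfrac23.\tag{3.6}
$$
To see this, first let $\gamma<2/3$. By (3.5), $\Phi(B_n)$ and the coefficient of $\nabla v_n$ in $D\Phi(B_n):R(B_n,\chi_n\nabla v_n)$ converge strongly in $L^2$. Also $\nabla\Phi(B_n)^{1/2}$ converges weakly in $L^2$. Thus every term in the identity for (3.1) converges, except possibly the Hessian term. That term is a negative multiple of $\iint\varphi|\nabla\Phi(B_n)^{1/2}|^2$, so lower semicontinuity gives (3.6). The case $\gamma=2/3$ follows by dominated convergence.

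Finally, the data are attained strongly:
$$
\operatorname*{ess\,lim}_{t\to0}\big(\|v(t)-v_0\|_2+\|B(t)-B_0\|_1\big)=0.\tag{3.7}
$$
Indeed, (3.6) with $\gamma=1/2$ gives
$$
\operatorname*{ess\,liminf}_{t\to0}\int\sigma_i(B(t))\phi\ge\int\sigma_i(B_0)\phi
$$
for smooth $\phi\ge0$. By density in $L^2$ this also holds for $\phi=\sigma_i(B_0)$. Now expand $\|v(t)-v_0\|_2^2+\|\sigma(B(t))-\sigma(B_0)\|_2^2$, and use (1.3) and the weak continuity of $v$.

It remains to prove parts (ii) and (iii) of Theorem 1, and then to deduce (c).

## 4. The singular times

Let $\mathcal T$ be the open set of times $t>0$ having a neighbourhood on which some subsequence of $(v_n,B_n)$ is bounded in the spaces (1.5). Put $\Sigma=[0,\infty)\setminus\mathcal T$.

On such a neighbourhood, interpolation gives $v_n\to v$ in $L^2V$ and $B_n\to B$ in $L^2L^2$ along that subsequence. The stress equation therefore holds there in the ordinary weak sense, with $\partial_tB\in L^2(H^1)^*$. Testing it with $D\Phi(B)\varphi$ gives
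$$
\mathcal N(\Phi,\varphi)=0\qquad\text{for }\Phi\in C_c^2,\quad\operatorname{supp}\varphi\subset\mathcal T\times\overline\Omega.\tag{4.1}
$$

**Lemma 4.** *The set $\Sigma$ is Lebesgue null. There are $c_0,c_1>0$ such that, with $y=1+\|\nabla v\|_2^2+c_1\|B\|_2^2$,*
$$
(s,\,s+c_0y(s)^{-2})\subset\mathcal T\qquad\text{for a.e. }s.
$$

*Proof.* Uniformly in $n$ we have $|\operatorname{div}F|\le C(|\nabla B|+|v||\nabla v|)$. Testing (3.1) with $\mathcal Av$ and with $B$ gives
$$
\begin{aligned}
\tfrac d{dt}\|\nabla v\|_2^2+\nu\|\mathcal Av\|_2^2&\le C\|\nabla B\|_2^2+C\|\nabla v\|_2^3\|\mathcal Av\|_2,\\
\tfrac d{dt}\|B\|_2^2+2\varepsilon\|\nabla B\|_2^2&\le C+C\|\nabla v\|_2\|B\|_2^{1/2}\|B\|_{H^1}^{3/2}.
\end{aligned}
$$
For $c_1$ large it follows that
$$
y_n'+c\big(\|\mathcal Av_n\|_2^2+\|\nabla B_n\|_2^2\big)\le Cy_n^3 .
$$
Hence $(s,s+c_0y_*(s)^{-2})\subset\mathcal T$ whenever $y_*(s):=\liminf_n y_n(s)$ is finite.

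By (3.4) and (3.5), $y_n^{1/3}$ is bounded in $L^1_{\rm loc}$, so $y_*<\infty$ a.e. A time $s\in\Sigma$ with $y_*(s)<\infty$ is the left endpoint of a component of $\mathcal T$, and there are only countably many of these. Thus $|\Sigma|=0$. The strong convergence noted above gives $y_*\le y$ a.e. on $\mathcal T$. ∎

We only know that $y^{1/3}$ is integrable, which is too weak for Leray's argument. The next lemma shows that smallness of the viscous dissipation alone improves the scaled size of $B$.

In the rest of this section we work with the limit $(v,B)$ and put $G=\|\nabla v\|_2^2$. Fix $t_0>0$. For $\ell^2<t_0$, say that $\Pi(\ell,\lambda)$ holds if
$$
\ell\|b(t)\|_2^2\le\lambda^2\quad\text{on at least half, in measure, of }(t_0-\ell^2,\,t_0-\ell^2/2).
$$
Suppose that $\Pi(\ell,\lambda)$ holds and that
$$
\int_{t_0-\ell^2}^{t_0}G\le\delta\ell .\tag{4.2}
$$
By Chebyshev's inequality, there is then a set of times $s\in(t_0-\ell^2,t_0-\ell^2/2)$ of positive measure with
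$$
\ell\|b(s)\|_2^2\le\lambda^2,\qquad\ell G(s)\le8\delta.\tag{4.3}
$$

**Lemma 5.** *For every $\lambda_0>0$ there are $\theta,\delta,\ell_0\in(0,\frac12)$, independent of $t_0$, with the following property. If $\ell\le\ell_0$, $\lambda\ge\lambda_0$ and (4.2) holds, then $\Pi(\ell,\lambda)$ implies $\Pi(\theta\ell,\lambda/2)$.*

*Proof.* In this proof $C$ is independent of $\theta,\delta,\ell,\lambda,\lambda_0$. Put
$$
\Lambda=\theta^{-3/2},\qquad k=\Lambda\lambda\ell^{-2},\qquad W=(1+b/k)^{1/3}-1 .
$$
Then $b=k(W^3+3W^2+3W)$.

Let $v^\flat$ be the projection of $v$ onto the Stokes eigenfunctions with eigenvalue at most $\ell^{-2}$, and let $v^\sharp=v-v^\flat$. Then $\|v^\sharp\|_2^2\le\ell^2G$ and $\|v^\flat\|_{H^3}\le C\ell^{-2}G^{1/2}$. By interpolation,
$$
\|\nabla v^\flat\|_q\le C\ell^{3/q-3/2}G^{1/2}\qquad(2\le q\le\infty).
$$

We estimate the energy carried by high frequencies of $v$ and large values of $b$:
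$$
Y=\|v^\sharp\|_2^2+k\int_\Omega\big(W^3+\tfrac32W^2\big)=\int_\Omega(|v|^2+b)-\|v^\flat\|_2^2-\int_\Omega\Phi ,
$$
where $\Phi=\frac32k\big((1+b/k)^{2/3}-1\big)$. By (b) and (3.6), for $s<t$ outside a null set,
$$
\begin{aligned}
\big[\|v^\flat\|_2^2\big]_s^t&=2\int_s^t\!\!\int_\Omega(v\otimes v-aB):\nabla v^\flat-\nu|\nabla v^\flat|^2,\\
\Big[\int_\Omega\Phi\Big]_s^t&\ge\int_s^t\!\!\int_\Omega3\varepsilon k|\nabla W|^2+\frac{2aB:\nabla v-\kappa(b-3)}{1+W}.
\end{aligned}
$$
Subtract both from (1.3). The viscous terms combine with a favourable sign. For the others use
$$
\begin{gathered}
\Big|\int v\otimes v:\nabla v^\flat\Big|=\Big|\int v^\sharp\cdot(v\cdot\nabla)v^\flat\Big|\le\|v^\sharp\|_2\|v\|_6\|\nabla v^\flat\|_3,\\
b\le Ck(W+W^3),\qquad\frac b{1+W}\le3k(W+W^2),\qquad\frac{(3-b)W}{1+W}\le\frac3k .
\end{gathered}
$$
The result is
$$
\begin{aligned}
[Y]_s^t+3\varepsilon k\int_s^t\|\nabla W\|_2^2\le C\int_s^t\Big\{&\ell^{-1/2}GY^{1/2}+k^{-1}\\
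&+kG^{1/2}\big(\|W\|_2+\ell^{-3/2}\|W\|_3^3+\|W\|_3\|W\|_6\big)\Big\}.
\end{aligned}\tag{4.4}
$$

Choose $s$ as in (4.3), outside the null set, and define the finite number
$$
Z=\frac1{k\ell^3}\operatorname*{ess\,sup}_{(s,t_0)}Y+\frac1{\ell^3}\int_s^{t_0}\|\nabla W\|_2^2 .
$$
On $(s,t_0)$ we have $\|W\|_2^2+\|W\|_3^3\le\ell^3Z$, and $\int_s^{t_0}\|W\|_6^2\le C\ell^3Z$. Also $Y(s)\le\ell^2G(s)+\|b(s)\|_2^2/k$. Divide (4.4) by $k\ell^3=\Lambda\lambda\ell$ and use (4.2) and (4.3):
$$
Z\le C\Big(\Lambda^{-2}+\frac\delta{\lambda_0}+\frac{\ell_0^3}{\lambda_0^2}+\frac{\delta Z^{1/2}}{\lambda_0^{1/2}}+\delta^{1/2}\big(Z^{1/2}+Z+Z^{5/6}\big)\Big).
$$
No power of $Z$ exceeds one. Hence $Z\le C\Lambda^{-2}$, once $\delta$ and $\ell_0$ are small in terms of $\theta$ and $\lambda_0$.

By Chebyshev's inequality, on at least half of $(t_0-\theta^2\ell^2,\,t_0-\theta^2\ell^2/2)$ we have $\|W\|_6^2\le C\ell\theta^{-2}\Lambda^{-2}=C\ell\theta$. At those times
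$$
\|b\|_2\le Ck\big(\|W\|_2+\|W\|_6^3\big)\le Ck\ell^{3/2}\Lambda^{-1}=C\lambda\ell^{-1/2}.
$$
Thus $\theta\ell\|b\|_2^2\le C\theta\lambda^2$. It suffices to fix $\theta$ with $C\theta\le1/4$. ∎

**Proof of Theorem 1(ii).** Choose $\lambda_0$ small, and then decrease $\delta$ and $\ell_0$, so that
$$
\ell_0+8\delta+c_1\lambda_0^2<c_0^{1/2}.
$$
Let $\ell\le\ell_0$ and $\ell^2<t_0$. By (3.5), $\Pi(\ell,2^j\lambda_0)$ holds for some $j=j(\ell)$ independent of $t_0$.

Suppose that (4.2) holds at each of the scales $\ell,\theta\ell,\dots,\ell'=\theta^j\ell$. Lemma 5 then gives $\Pi(\ell',\lambda_0)$. By (4.3), $\ell'y(s)<c_0^{1/2}$ on a subset of $(t_0-\ell'^2,t_0)$ of positive measure. Lemma 4 shows that $t_0\in\mathcal T$.

Since $G\in L^1(0,\infty)$, this criterion with $\ell=\ell_0$ applies to all large $t_0$. So $\Sigma$ is compact.

The criterion also shows that each $t_0\in\Sigma\setminus\{0\}$ is the centre of arbitrarily short intervals $J$ with $\int_JG\ge c|J|^{1/2}$. By Vitali's covering lemma, $\mathcal H^{1/2}(\Sigma)\le C\int_OG$ for every open set $O\supset\Sigma$. Since $|\Sigma|=0$, we conclude that $\mathcal H^{1/2}(\Sigma)=0$. ∎

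## 5. Interior partial regularity

Let $K_r(x)$ be the ball of radius $r$ about $x$. For $z=(t,x)$ put
$$
Q_r(z)=(t-r^2,t]\times K_r(x),\qquad Q_r^*(z)=(t-r^2,t+r^2)\times K_r(x).
$$
The parabolic Hausdorff measure $\mathcal P^s$ is defined using covers by cylinders $Q^*_{r_i}$ and the sums $\sum r_i^s$. In this section we work with the approximations (3.1).

### Local equations

Fix a ball $K$ with $2K\Subset\Omega$. For $f\in W^{-1,q}(2K)$, $1<q<\infty$, let $\mathfrak p(f)$ be the mean-zero pressure of the stationary Stokes problem on $2K$ with force $f$ and zero boundary values. The map $\mathfrak p:W^{-1,q}\to L^q$ is bounded [13, Theorem IV.6.1]. Moreover $\Delta\mathfrak p(f)=\operatorname{div}f$ and $\nabla\mathfrak p(\nabla\pi)=\nabla\pi$. Following [21], set
$$
h=\nabla\mathfrak p(v),\qquad u=v-h,\qquad p=\mathfrak p\big(\operatorname{div}(\nu\nabla v+F)\big).
$$
The field $h$ is the gradient of a harmonic function. By (3.4), $|h|+|\nabla h|\le N$ on $K$, for some $N\ge1$ independent of $n$ and $t$. By (3.4) and (3.5), $F$ and $p$ are bounded in $L^2(J;L^{6/5}(K))$, uniformly over unit intervals $J$.

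Put $\beta=N^2+b$, $e=|u|^2+\beta$ and $k=4N+3\kappa$. Then on $(0,\infty)\times K$,
$$
\begin{aligned}
&\partial_tu-\nu\Delta u+\nabla p=\operatorname{div}F,\qquad \operatorname{div}u=\operatorname{div}v=0,\\
&|\partial_t\beta+v\cdot\nabla\beta-\varepsilon\Delta\beta|\le(2|\nabla u|+k)\beta,\\
&\partial_te-\varepsilon\Delta e-(\nu-\varepsilon)\Delta|u|^2+2\nu|\nabla u|^2+\operatorname{div}\mathcal J\le ke,\\
&|F|\le2e,\qquad|v|\le|u|+k,\qquad|\mathcal J|\le6(e+|p|)(|u|+k).
\end{aligned}\tag{5.1}
$$
The first line follows by applying $\mathfrak p$ to the momentum equation. The second follows from (1.2).

For the third, multiply the first line by $2u$ and add the equation for $b$. The terms $2a\chi B:\nabla v$ cancel. By (3.3), the flux is
$$
\mathcal J=2pu-2Fu+(b-\xi)v,
$$
and the right-hand side is $2F:\nabla h-\kappa(b-3)\le ke$.

The relations (5.1) are preserved by parabolic rescaling with a factor $r\le1$. Here $u,v$ are multiplied by $r$, the fields $\beta,p,F$ by $r^2$, and $\mathcal J$ by $r^3$, while $k$ is replaced by $kr$.

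On $Q_r=Q_r(z)$ define the scale-invariant quantities
$$
\begin{aligned}
E(r)&=\frac1r\Big(\sup_t\int_{K_r}e+\iint_{Q_r}|\nabla u|^2\Big),& P(r)&=r^{-3/2}\|p\|_{L^2L^{6/5}(Q_r)},\\
U(r)&=\frac1{r^3}\iint_{Q_r}|u|^2,& D(r)^2&=U(r)+\frac1r\iint_{Q_r}|\nabla u|^2 .
\end{aligned}
$$
Note that $U\le D^2\le E$.

**Lemma 6.** *There are $\theta\in(0,\frac14)$ and $C_1\ge1$, depending only on $\nu$ and $\varepsilon$, with the following property. Put $\Psi=E+\theta^2P$. If $D(r)\le1$ and $kr\le1$, then*
$$
\Psi(\theta r)\le\big(\tfrac14+C_1(D(r)+kr)\big)\Psi(r)+C_1U(r),\tag{5.2}
$$
$$
U(\theta r)\le\tfrac14U(r)+C_1\Psi(r)^2.\tag{5.3}
$$

*Proof.* Rescale so that $r=1$, $z=0$ and $k\le1$. Quantities written without an argument are taken at radius $1$.

*Stress.* Apply Lemma 3 with $\phi=1$ on $K_{1/2}$. Since $D,k\le1$, we have $\|\tilde g\|_{L^2(Q_1)}\le C$. Together with (2.1) and $\||u|^2\|_{6/5}\le\|u\|_2\|u\|_3$, this gives the linear bound
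$$
\|e\|_{L^2L^{6/5}(Q_{1/2})}\le CE.\tag{5.4}
$$

*Pressure.* Let $p_1=\Delta^{-1}\operatorname{div}\operatorname{div}(F1_{Q_{1/2}})$ on $\mathbb R^3$. By the Calderón–Zygmund inequality and (5.4), $\|p_1\|_{L^2L^{6/5}}\le CE$. The function $p-p_1$ is harmonic in $K_{1/2}$. Its $L^{6/5}(K_\theta)$ norm is therefore at most $C\theta^{5/2}$ times its $L^{6/5}(K_{1/2})$ norm. Hence
$$
P(\theta)\le C\theta P+C\theta^{-3/2}E.\tag{5.5}
$$

*Energy.* Let $\Gamma$ be the heat kernel of $\partial_t-\varepsilon\Delta$. Test the third line of (5.1) with $\varphi=\eta\,\Gamma(\theta^2-t,x)$, where $\eta$ is a cutoff equal to $1$ on $Q_{1/4}$ and vanishing near the parabolic boundary of $Q_{1/2}$. Then $\varphi\ge c\theta^{-3}$ on $Q_\theta$, and $|(\partial_t+\varepsilon\Delta)\varphi|\le C$. Since $\|u\|_{L^2L^6(Q_1)}\le CD$, (5.4) gives
$$
\iint_{Q_{1/2}}|\mathcal J|\le C(D+k)(E+P).
$$
Therefore
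$$
E(\theta)\le C\theta^2E+C_\theta\big(U+(D+k)(E+P)\big).
$$
Adding $\theta^2$ times (5.5) gives (5.2), with $C\theta^{1/2}$ in place of $\frac14$.

*Velocity.* Let $u_1$ solve $(\partial_t-\nu\Delta)u_1=\operatorname{div}\big((F-pI)1_{Q_{1/2}}\big)$ on $\mathbb R\times\mathbb R^3$ and vanish in the past. Plancherel's theorem and the embedding $L^{6/5}\subset\dot H^{-1}$ give $\|u_1\|_{L^2L^2}\le C(E+P)$. Since $u-u_1$ is caloric in $Q_{1/2}$,
$$
U(\theta)\le C\theta^2U+C_\theta(E+P)^2 .
$$
Choosing $\theta$ small proves both claims. ∎

**Lemma 7.** *There is $\delta_*>0$ with the following property. For each $r_0\le\delta_*/k$ there are $r_1=\theta^jr_0$ and $C$, both independent of $n$ and $z$, such that if $Q_{r_0}(z)\subset(0,\infty)\times K$ and*
$$
D(r)\le\delta_*\qquad\text{for }r=r_0,\theta r_0,\dots,r_1,
$$
*then $|u|+\beta\le C$ on $Q_{r_1/4}(z)$.*

*Proof. Step 1: smallness at one scale.* If $8C_1\delta_*\le1$, then (5.2) gives $\Psi(\theta r)\le\frac12\Psi(r)+C_1\delta_*^2$ at the listed scales. The quantity $\Psi(r_0)$ is bounded independently of $n$ and $z$. So we can fix $j$ such that $\Psi(r_1)\le3C_1\delta_*^2$.

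*Step 2: decay.* Put $\Xi=\Psi+4C_1U$. By (5.2), (5.3) and $D\le\Xi^{1/2}$,
$$
\Xi(\theta r)\le\big(\tfrac14+C_1(\Xi(r)^{1/2}+kr)+4C_1^2\,\Xi(r)\big)\Psi(r)+2C_1U(r)\le\tfrac12\Xi(r),
$$
provided $\Xi(r)$ and $kr$ are small enough. For any centre $z'\in Q_{r_1/2}(z)$, Step 1 gives $\Xi(r_1/2)\le CC_1^2\delta_*^2$. For small $\delta_*$ the inequality can therefore be iterated.

Thus, for some $\alpha\in(0,1)$, we have $E(\rho)\le C\rho^{2\alpha}$ at all these centres and for all $\rho\le r_1/2$. From now on constants may depend on $r_1$ and $K$. Let $d=|x-x'|+|t-t'|^{1/2}$, where $z'=(t',x')$. The Cauchy–Schwarz inequality on dyadic shells gives
$$
\iint_{Q_\rho(z')}d^{-3}(1+|\nabla u|)+d^{-4}(1+|u|)\le C\rho^\alpha.\tag{5.6}
$$

*Step 3: $\beta$ is bounded.* Let $Q=Q_{r_1/2}(z)$. Test the second line of (5.1) with $\Gamma(t'-t,x'-x)$ times a cutoff at scale $\rho$, and integrate the transport term by parts. Since $\Gamma\le Cd^{-3}$ and $|\nabla\Gamma|\le Cd^{-4}$, (5.6) shows that $f=\beta$ satisfies
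$$
f(z')\le C\rho^{-5}+C\rho^\alpha\sup_{Q_\rho(z')}f\qquad\text{whenever }Q_\rho(z')\subset Q.\tag{5.7}
$$
Let $\varrho(z')$ be the largest such radius, and take $\rho=\tau\varrho(z')$ with $\tau\le\frac12$. On $Q_\rho(z')$ we have $\varrho\ge\varrho(z')/2$. Hence
$$
\sup_Q\varrho^5f\le C\tau^{-5}+32C\tau^\alpha\sup_Q\varrho^5f .
$$
The supremum is finite for each $n$, so the last term can be absorbed when $\tau$ is small. Thus $\beta\le C$ on $Q_{r_1/3}(z)$.

*Step 4: $u$ is bounded.* Now let $Q=Q_{r_1/3}(z)$ and $Q_\rho(z')\subset Q$. Let $(u_1,p_1)$ solve the evolutionary Stokes system on $\mathbb R^3$ with force $\operatorname{div}(F1_{Q_\rho(z')})$ and vanish in the past. The gradient of the Oseen kernel is bounded by $Cd^{-4}$, and $|F|\le C+2|u|^2$ on $Q$. So (5.6) gives
$$
|u_1(z')|\le C\rho^\alpha\Big(1+\sup_{Q_\rho(z')}|u|\Big).
$$
As in Lemma 6, $\|u_1\|_{L^2L^2}+\|p_1\|_{L^2L^{6/5}}\le C$.

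In $Q_\rho(z')$ we have $(\partial_t-\nu\Delta)(u-u_1)=-\nabla(p-p_1)$, where $p-p_1$ is harmonic in $x$. The right-hand side therefore has norm at most $C\rho^{-5/2}$ in $L^1L^\infty(Q_{\rho/2}(z'))$. The interior estimate for the heat equation gives $|(u-u_1)(z')|\le C\rho^{-5/2}$. So $f=|u|$ satisfies (5.7), and the argument of Step 3 finishes the proof. ∎

**Proof of Theorem 1(iii).** Pass to a subsequence along which $|\nabla v_n|^2\,dx\,dt$ converges weakly-$*$ to a finite measure $\mu$. Let $\mathcal O\subset(0,\infty)\times\Omega$ be the open set of points having a neighbourhood on which $(v_n,B_n)$ is uniformly bounded. Let $S$ be its complement.

Fix $\gamma\in(0,1)$. We claim that $z_0=(t_0,x_0)$ lies in $\mathcal O$ if
$$
\mu\big(\overline{Q_\rho^*(z_0)}\big)\le\rho^{1+\gamma}\qquad\text{for all small }\rho.\tag{5.8}
$$
Take $K$ centred at $x_0$. Since $|\nabla h_n|\le N$, (5.8) gives $\limsup_n\iint_{Q_\rho^*}|\nabla u_n|^2\le C\rho^{1+\gamma}$.

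For small $r$, choose $\bar r=2^mr\in[r^{1/2},2r^{1/2})$. Poincaré's inequality on successive dyadic balls gives, at each time,
$$
r^{-3/2}\|u\|_{L^2(K_r)}\le C\bar r^{-3/2}\|u\|_{L^2(K_{\bar r})}+C\sum_{i=1}^m(2^ir)^{-1/2}\|\nabla u\|_{L^2(K_{2^ir})}.
$$
Take $L^2$ norms over $|t-t_0|<r^2$. If $D_n^*(r)$ denotes $D$ computed on $Q_r^*(z_0)$, we obtain
$$
\limsup_nD_n^*(r)\le C\big(r^{1/4}+r^{\gamma/4}\big).
$$
Choose $r_0$ so small that the right-hand side is less than $\delta_*$ for $r\le r_0$, and let $r_1$ be given by Lemma 7. Put $z=(t_0+r_1^2/32,\,x_0)$. Then $Q_r(z)\subset Q_r^*(z_0)$ for $r\ge r_1$. Only finitely many scales occur in Lemma 7, so it applies for all large $n$. Since $Q_{r_1/4}(z)$ is a neighbourhood of $z_0$, the claim follows.

Thus (5.8) fails at every point of $S$. Vitali's lemma gives $\mathcal P^{1+\gamma}(S)<\infty$ for every $\gamma\in(0,1)$. Hence $S$ has parabolic dimension at most $1$.

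On $\mathcal O$ the uniform bounds allow passage to the limit in (3.1), so (1.1) holds there in distributions. We bootstrap as in Serrin [18]. Suppose that $v,B\in L^qW^{m,q}$ locally, for all $q<\infty$; this is true for $m=0$. With $\omega=\operatorname{curl}v$, apply interior $L^q$ estimates successively to
$$
\begin{gathered}
(\partial_t-\nu\Delta)\omega=\operatorname{curl}\operatorname{div}(aB-v\otimes v),\qquad-\Delta v=\operatorname{curl}\omega,\\
(\partial_t-\varepsilon\Delta)B=R(B,\nabla v)-\textstyle\sum_j\partial_j(v_jB).
\end{gathered}
$$
They give $\omega\in L^qW^{m,q}$, then $v\in L^qW^{m+1,q}$, then $B\in L^qW^{m+1,q}$, all locally.

By induction and the equations, $\partial_t\nabla^m\omega$ and $\partial_t\nabla^mB$ lie in $L^q_{\rm loc}$ for all $m$ and $q$. So $\nabla^m\omega$ and $\nabla^mB$ are continuous. Every $\nabla^mv$ is then locally bounded, and hence continuous because $v\in C_wH$. Finally $\partial_tB$ is continuous, so the stress equation holds classically on $\mathcal O$. ∎

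## 6. Removing the singular set

We now prove (c), which completes the proof of Theorem 1.

First let $\Phi\in C_c^2(\mathrm{Sym})$. By (a), for $\varphi$ supported in $t>0$,
$$
\mathcal N(\Phi,\varphi)=\iint f_0\,\partial_t\varphi+f_1\cdot\nabla\varphi+f_2\,\varphi,
$$
where $f_0\in L^\infty$, $f_1\in L^2$ and $f_2\in L^1$ on bounded time intervals. This formula extends to Lipschitz $\varphi$.

By (4.1), the classical equation on $\mathcal O$ and a partition of unity, $\mathcal N(\Phi,\varphi)=0$ whenever $\varphi$ is supported in the relatively open set $\mathcal O\cup(\mathcal T\times\overline\Omega)$. The complement $S'$ of this set in $(0,\infty)\times\overline\Omega$ lies in $S\cup(\Sigma\times\partial\Omega)$.

If an interval $J$ has length $r^2$, then $J\times\partial\Omega$ is covered by $Cr^{-2}$ cylinders of radius $r$. These contribute $Cr=C|J|^{1/2}$ to the sum defining $\mathcal P^3$. Therefore parts (ii) and (iii) give
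$$
\mathcal P^3(S')\le\mathcal P^3(S)+C\,\mathcal H^{1/2}(\Sigma)=0 .
$$

Let $\varphi\in C_c^\infty((0,\infty)\times\overline\Omega)$ and $\tau\in(0,1)$. Cover the compact set $S'\cap\operatorname{supp}\varphi$ by finitely many cylinders $Q_{r_i}^*$ with $\sum r_i^3<\tau$. Let $\eta_i$ be standard cutoffs equal to $1$ on $Q^*_{r_i}$ and supported in $Q^*_{2r_i}$, and put $\eta=\max_i\eta_i$. Then
$$
\|\partial_t\eta\|_{L^1}+\|\nabla\eta\|_{L^2}^2+|\operatorname{supp}\eta|\le C\sum r_i^3\le C\tau .
$$
Consequently $\mathcal N(\Phi,\varphi)=\mathcal N(\Phi,\eta\varphi)\to0$ as $\tau\to0$.

By (3.7), the identity $\mathcal N(\Phi,\varphi)=0$ extends to test functions that do not vanish at $t=0$.

For a general admissible $\Phi$, apply the identity to $\Phi(B)\vartheta(B/j)$, where $\vartheta\in C_c^\infty(\mathrm{Sym})$ equals $1$ near $0$. These functions are admissible uniformly in $j$. By (a) and dominated convergence we may let $j\to\infty$. This proves (c). ∎

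## 7. Proof of Theorem 2

**(i)** Write $\sigma=\sigma(B)$, $\bar\sigma=\sigma(\bar B)$ and $w=v-\bar v$. The functions $\bar v,\bar B$ and their gradients are bounded. Define
$$
f_i(B,X)=\frac{M_i:R(B,X)}{2\sigma_i(B)} .
$$
The vector $f=(f_1,\dots,f_6)$ is affine in $X$, say $f(B,X)=f^0(B)+f^1(B)X$. By (1.2),
$$
2\sigma(B)\cdot f(B,X)=2aB:X-\kappa(b-3).\tag{7.1}
$$
The functions $f^0,f^1$ are smooth on $\{B\ge0\}$ and are $O(|\sigma|)$. It follows that
$$
|f^0(B)-f^0(\bar B)|+|f^1(B)-f^1(\bar B)|\le C|\sigma-\bar\sigma|.\tag{7.2}
$$
Indeed, if $|\sigma|\le2\sup|\bar\sigma|$, this is a Lipschitz bound on a compact set. Otherwise it follows from $|\bar\sigma|\le|\sigma|\le2|\sigma-\bar\sigma|$.

Each $\sigma_i$ is admissible. So (c) is the weak form of
$$
(\partial_t+v\cdot\nabla-\varepsilon\Delta)\sigma_i=\varepsilon|\nabla\sigma_i|^2/\sigma_i+f_i(B,\nabla v),
$$
and $\bar\sigma_i$ satisfies the corresponding equation a.e. By (a) and density, we may test this equation with $\bar\sigma_i$, and (b) with $\bar v$. The diffusion terms in the equation for $\int\sigma_i\bar\sigma_i$ combine to
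$$
\varepsilon\Big(\frac{\bar\sigma_i}{\sigma_i}|\nabla\sigma_i|^2-2\nabla\sigma_i\cdot\nabla\bar\sigma_i+\frac{\sigma_i}{\bar\sigma_i}|\nabla\bar\sigma_i|^2\Big)\ge0 .
$$
Hence, for a.e. $t$,
$$
\begin{aligned}
\Big[\int\sigma\cdot\bar\sigma\Big]_0^t&\ge\int_0^t\!\!\int(\sigma-\bar\sigma)\cdot(w\cdot\nabla)\bar\sigma+\bar\sigma\cdot f(B,\nabla v)+\sigma\cdot f(\bar B,\nabla\bar v),\\
\Big[\int v\cdot\bar v\Big]_0^t&=\int_0^t\!\!\int w\cdot(w\cdot\nabla)\bar v-2\nu\nabla v:\nabla\bar v-aB:\nabla\bar v-a\bar B:\nabla v .
\end{aligned}
$$
Add (1.3) for the two solutions, subtract twice each of these relations, and use (7.1). We obtain
$$
[\mathcal E]_0^t+2\nu\int_0^t\|\nabla w\|_2^2\le C\int_0^t\mathcal E+2\int_0^t\!\!\int\mathcal Z,
$$
where
$$
\begin{aligned}
\mathcal Z&=\sigma\cdot\big[f(B,\nabla\bar v)-f(\bar B,\nabla\bar v)\big]-\bar\sigma\cdot\big[f(B,\nabla v)-f(\bar B,\nabla v)\big]\\
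&=(\sigma-\bar\sigma)\cdot\big[f(B,\nabla\bar v)-f(\bar B,\nabla\bar v)\big]-\bar\sigma\cdot\big[f^1(B)-f^1(\bar B)\big]\nabla w .
\end{aligned}
$$
By (7.2), $|\mathcal Z|\le C|\sigma-\bar\sigma|^2+\nu|\nabla w|^2$. Gronwall's lemma proves (i).

**(ii)** By (a) and (2.1), $B\in L^2L^{6/5}$, so $|v||B|$ is integrable. Hence $\mathcal N(\beta_i,\varphi)$ is defined for $\varphi$ supported in $t<T$.

Apply (c) to the concave admissible functions $j\beta_i/(j+\beta_i)$, drop the nonpositive Hessian term, and let $j\to\infty$. This gives $\mathcal N(\beta_i,\varphi)\ge0$ for all $\varphi\ge0$.

Now let $\varphi=\varphi(t)\ge0$ be nonincreasing. By (1.2), (1.3) and the assumed kinetic energy balance,
$$
\sum_i\mathcal N(\beta_i,\varphi)=\int_0^T(-\varphi')\Big(\Big[\int_\Omega b\Big]_0^t-\int_0^t\!\!\int_\Omega\operatorname{tr}R(B,\nabla v)\Big)dt\le0 .
$$
So each $\mathcal N(\beta_i,\cdot)$ vanishes on such functions. Every test function is dominated in absolute value by one of them, so positivity forces $\mathcal N(\beta_i,\cdot)=0$. Since the $M_i$ form a basis, this is the ordinary weak form of the stress equation. ∎
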